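\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}

\title[Nonradial stability of decreasing Keller--Segel profiles]
{Nonradial stability of all decreasing self-similar blow-up profiles for the Keller--Segel equation in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Keller--Segel system, self-similar blow-up, nonradial stability, nondegeneracy, maximum principle}

\begin{document}

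\begin{abstract}
Nonradial stability of self-similar blow-up for the parabolic-elliptic Keller--Segel equation has been known only in dimension three, for the explicit profile and for matched profiles of large index. We treat every radially decreasing profile in every dimension $d\ge3$. If the scaling mode of the reduced mass has $N$ zeros, the spectrum of the linearized operator in the closed left half-plane consists of $N$ simple radial eigenvalues below $-1$ and the eigenvalues due to scaling and translation. The blow-up is then stable along a $C^1$ manifold of codimension $N$ in $L^p$, $d/2<p<d$. In particular, the explicit profile is stable in all dimensions. We also classify the decreasing profiles: there is exactly one for each $N\ge0$ if $3\le d\le9$, and only the explicit one if $d\ge10$. The proofs use maximum principles and exact identities, with no asymptotic parameter and no computer assistance.
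\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The parabolic--elliptic Keller--Segel system \cite{KS} can be written as
\begin{equation}\label{KS}
 u_t=\Delta u+\nabla\cdot(u\nabla\Delta^{-1}u),\qquad x\in\R^d .
\end{equation}
For $d\ge3$ it has solutions $(T-t)^{-1}U(x/\sqrt{T-t})$, where
\begin{equation}\label{profile}
 \Delta U-\tfrac12\Lambda U+\nabla\cdot(U\nabla\Delta^{-1}U)=0,
 \qquad \Lambda=2+x\cdot\nabla .
\end{equation}
One profile is explicit \cite{BCKSV}:
\[
 U_e=\frac{4(d-2)(2d+r^2)}{(2(d-2)+r^2)^2},\qquad r=|x|.
\]
For $3\le d\le9$, infinitely many others have been obtained by shooting \cite{HMV,BCKSV} and by matched asymptotics \cite{NWZ}. Radial type~I blow-up is asymptotically self-similar \cite{GMS}. Moreover, for $3\le d\le9$, every blow-up solution with bounded, integrable, radially nonincreasing data is described by a nonconstant nonincreasing profile \cite{CS}.

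\emph{Radial stability.} Glogi\'c and Sch\"orkhuber \cite{GS} proved that $U_e$ is radially stable for $d=3$. Collot and Zhang \cite{CZ} proved finite-codimensional radial stability for the other profiles. For $U_e$ in dimensions $d\ge4$, their stability theorem assumes a spectral property that was known only numerically. They also conjectured that zero is never a radial eigenvalue.

\emph{Nonradial stability.} Z.~Li and Zhou \cite{LZ} proved that $U_e$ is stable under general perturbations for $d=3$. T.~Li, Sun and Zhang \cite{LSZ} then determined the unstable spectrum of the matched profiles of \cite{NWZ}, for $d=3$ and sufficiently large index, and deduced finite-codimensional stability. Their proof relies on closeness to a stationary core and to the singular solution. To our knowledge, no nonradial mode stability result was available for the excited profiles of small index, or for any profile when $d\ge4$.

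\subsection{Main results}

A \emph{decreasing profile} is a smooth, positive, radial, nonincreasing and nonconstant solution of \eqref{profile}. Here $\nabla\Delta^{-1}U=\phi\,x$, with the reduced mass
\[
 \phi(r)=r^{-d}\int_0^rU(s)s^{d-1}\,ds .
\]
No behavior at infinity is assumed. The \emph{index} $N$ of $U$ is the number of zeros of $\Lambda\phi$ in $\{r>0\}$. The profile $U_e$ has index $0$.

\begin{proposition}[The decreasing profiles]\label{prop:class}
If $3\le d\le9$, there is exactly one decreasing profile of each index $N\ge0$, and there are no others. If $d\ge10$, the only decreasing profile is $U_e$.
\end{proposition}

Fix $d/2<p<d$. The linearized operator is
\[
 Lf=-\Delta f+\tfrac12\Lambda f-2Uf-\nabla\Delta^{-1}U\cdot\nabla f-\nabla U\cdot\nabla\Delta^{-1}f ,
\]
realized so that $-L$ generates a semigroup on $L^p(\R^d)$; see Section~\ref{sec:real}.

\begin{theorem}[Unstable spectrum]\label{thm:spec}
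Let $d\ge3$ and let $U$ be a decreasing profile of index $N$. There are $\varepsilon_0>0$ and $\lambda_1<\dots<\lambda_N<-1$ such that
\[
 \sigma(L)\cap\{\Re\lambda<2\varepsilon_0\}=\{\lambda_1,\dots,\lambda_N,-1,-\tfrac12\}.
\]
The eigenvalues $\lambda_1,\dots,\lambda_N,-1$ are algebraically simple, with radial eigenfunctions $f_1,\dots,f_N,\Lambda U$. The eigenvalue $-\frac12$ is semisimple, with eigenspace $\operatorname{span}\{\partial_1U,\dots,\partial_dU\}$.
\end{theorem}

Let $X_0\subset L^p$ be the kernel of the Riesz projection onto $\operatorname{span}\{f_1,\dots,f_N\}$.

\begin{theorem}[Finite-codimensional stability]\label{thm:stab}
Under the same assumptions, there are $C^1$ maps $\mathbf c$, $T$, $x_*$ from a neighborhood of $0$ in $X_0$ to $\R^N$, $\R$, $\R^d$, with values $0,1,0$ at the origin and with the following property. The solution of \eqref{KS} with datum
\begin{equation}\label{data}
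 u_0=U+v_0+\sum_{i=1}^N\mathbf c_i(v_0)f_i
\end{equation}
blows up at the time $T=T(v_0)$ and the point $x_*=x_*(v_0)$, and
\[
 u(t,x)=\frac1{T-t}\bigl(U+\widetilde u(t)\bigr)\Bigl(\frac{x-x_*}{\sqrt{T-t}}\Bigr),\qquad
 \|\widetilde u(t)\|_{W^{k,p}}\le C_k\|v_0\|_{L^p}(T-t)^{\varepsilon_0}
\]
for all $k\ge0$ and $T-\frac14\le t<T$. Conversely, let $u_0$ be close to $U$ in $L^p$. If, for some $(T,x_*)$ close to $(1,0)$, the remainder $\widetilde u(t)$ stays small in $L^p$ for all $t<T$, then $u_0$ has the form \eqref{data}.
\end{theorem}

\begin{corollary}[The explicit profile]
In every dimension $d\ge3$, all data sufficiently close to $U_e$ in $L^p$ produce type~I blow-up with profile $U_e$.
\end{corollary}

\subsection{Comments on the results}

\emph{Relation to earlier work.} The matched profiles of \cite{LSZ} have positive decreasing reduced mass \cite[Proposition~2.1]{LSZ}, so they are decreasing profiles (Lemma~\ref{lem:tail}). Taking $d=3$, $p=2$ and $N$ large, we recover the main spectral theorem of \cite{LSZ}. We also recover its stability theorem, for data that need only be close to $U$ in $L^2$. The case $d=3$, $N=0$ is that of \cite{LZ}. Theorem~\ref{thm:spec} also proves the spectral assumption of \cite{CZ} on $U_e$ and, for decreasing profiles, their nondegeneracy conjecture.

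\emph{What is not covered.} We make no claim about profiles that are not monotone. We also do not estimate $\varepsilon_0$. In particular, the sharp bound $1/4$ obtained in \cite{LSZ} for angular degrees $l\ge2$ is not extended here.

\subsection{Strategy of the proof}

\textbf{Step 1. The profiles.} The function $1/\phi$ is affine in $r^2$ for $U_e$. For any other decreasing profile, its deviation from this affine function satisfies a maximum principle. A second maximum principle bounds the logarithmic derivative of the excess slope. This forces the profile to oscillate about the singular solution with an explicit small amplitude.

\textbf{Step 2. The spectrum.} We use the partial localization of \cite{LZ}. In degree one we also use the wave operator of \cite{LWZ}, in the form given in \cite{LZ,LSZ}. In place of the energy estimates of these papers, we construct pointwise supersolutions. For $l\ge2$ the supersolution is the translation mode multiplied by $r^{l-1}$, a familiar choice for radial Schr\"odinger operators. In the radial sector we compare two Wronskians, in the spirit of uniqueness proofs for ground states such as \cite{Kw}.

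\textbf{Step 3. The nonlinear flow.} We construct a stable manifold by the Lyapunov--Perron method. As in \cite{GS,LZ}, the symmetry modes are then removed by adjusting the blow-up time and point.

Section~\ref{sec:prof} carries out Step~1 and proves Proposition~\ref{prop:class} for $d\ge10$. Sections~\ref{sec:spec} and~\ref{sec:nl} prove the two theorems. Appendix~\ref{app} counts the profiles for $d\le9$.

\subsection{Notations}

Put $n=d-2$ and $z=r^2/2$. Radial functions are viewed as functions of $z$. A prime denotes $d/dz$ and a dot denotes $r\,d/dr=2z\,d/dz$. We write
\[
 \T_\nu f=\dot f+\nu f,\qquad \T_\nu^{-1}f=\tfrac12z^{-\nu/2}\int_0^zf(s)s^{\nu/2-1}\,ds ,
\]
so that $U=\T_d\phi$. To a profile we attach
\begin{gather*}
 y=z\phi,\quad \psi=-\phi',\quad q=1/\phi,\quad \alpha=-\dot\phi/\phi=2yq',\quad \beta=d-\alpha=U/\phi,\\
 w=y-1,\quad \delta=2-\alpha,\quad j=\dot\alpha/\alpha,\quad
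 K=-z\psi'/\psi=1+\tfrac12(\alpha-j),\quad \sigma=d+2-2K .
\end{gather*}
Then $\Lambda\phi=\delta\phi$, $\beta=n+\delta$ and $U'=-\sigma\psi$. For $U_e$ we have $q=(n+z)/2$ and $\alpha=K=y<2$.

We often use the following consequence of variation of constants.
\begin{itemize}
\item[(T)] Suppose that $\dot f=(z+o(z))f+G$ as $z\to\infty$ and that $f$ grows at most polynomially. Then $G=O(z^k)$ implies $f=O(z^{k-1})$, and $G\sim Cz^k$ implies $f\sim-Cz^{k-1}$. Also $|f(z)|\lesssim z^{-1}\sup_{[z,\infty)}|G|$.
\end{itemize}

\section{Geometry of the decreasing profiles}\label{sec:prof}

\subsection{The phase plane and the tail}

Integrating \eqref{profile} over balls gives
\begin{equation}\label{phi}
 U'=(\tfrac12-\phi)U-\tfrac n2\phi,\qquad\text{that is,}\qquad
 2z\phi''+(d+2+2y-z)\phi'+\phi(d\phi-1)=0 .
\end{equation}
A regular solution is determined by $\phi(0)$. For a decreasing profile, $\psi(0)\neq0$ because $\phi$ is not constant, and $\psi=-\T_{d+2}^{-1}U'>0$. Hence $0<\alpha<d$ for $z>0$. Equation \eqref{phi} is equivalent to
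\begin{equation}\label{sys}
 \dot w=y\delta,\qquad \dot\delta=-\dot\alpha=(z-\beta)\delta-2\beta w .
\end{equation}
The point $(w,\delta)=(0,0)$ is the singular solution $\phi=1/z$ and is never reached. So the zeros of $w$ and $\delta$ are simple, and the orbit crosses the axes of the $(w,\delta)$-plane clockwise.

\begin{lemma}[The tail]\label{lem:tail}
Let $\phi>0$ be a regular solution of \eqref{phi} with $0<\alpha<d$ on $(0,\infty)$. Then $U'<0$, and the following hold.
\begin{enumerate}
\item[(i)] The function $z-\beta$ has a single zero $z_*$. For $z>z_*$ we have $\delta\dot\delta<0$ and $w\delta>0$.
\item[(ii)] $\dot\alpha\ge0$ wherever $w,\delta\ge0$, and $\dot\alpha\le0$ wherever $w,\delta\le0$.
\item[(iii)] As $z\to\infty$, $y\to c\in(0,\infty)\setminus\{1\}$, $\delta\sim2n(c-1)/z$, $\dot\delta=O(z^{-1})$ and $\partial_z^k\phi=O(z^{-1-k})$.
\end{enumerate}
\end{lemma}

\begin{proof}
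Where $z=\beta$ we have $(z-\beta)\dot{}=2\beta y>0$, which gives $z_*$. Where $\dot\delta=0$, differentiation of \eqref{sys} gives $\ddot\delta=\alpha(z-\beta)\delta$. Consequently:
\begin{equation}\label{escape}
 \text{if $\delta\dot\delta\ge0$ at a point beyond $z_*$, then $|\delta|$ increases from that point on.}
\end{equation}
So $\delta$ has a limit, and \eqref{sys} divided by $z$ gives $\delta(\infty)=2\beta(\infty)\phi(\infty)$. If $\phi(\infty)>0$, then $\alpha\to0$ and $\phi$ decreases to $1/d$. But then \eqref{phi} makes $\phi$ concave for large $z$, which is absurd. Hence $\phi$ and $\delta$ tend to $0$. Now (i) follows from \eqref{escape} and \eqref{sys}, and (ii) from (i) and \eqref{sys}.

Since $\delta\to0$, we have $y=O(z^{1/2})$, and (T) gives $\delta=O(z^{-1/2})$. Thus $\log y$ converges. The limit $c$ differs from $1$ because $|w|$ increases beyond $z_*$. The rest of (iii) follows from (T), applied to \eqref{sys} and to the derivatives of \eqref{sys} and \eqref{phi}. Finally, $U''=(\frac12-\phi)U'+(U+\frac n2)\psi$, and integration from infinity gives $U'<0$.
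\end{proof}

\subsection{Comparison with the explicit profile}

Set $\eta=q-(n+z)/2$ and $\xi=\eta'$, so that $\alpha-y=2y\xi$. From \eqref{phi} and $\dot\alpha=\alpha\delta+2y\dot\xi$ we obtain
\begin{align}
 \dot\xi&=(z+2\alpha-d-2)\xi-\eta,\label{xi1}\\
 \ddot\xi&=(z+2\alpha-d-2)\dot\xi+2\dot\alpha\xi
 =(z+2\alpha+4y\xi-d-2)\dot\xi+2\alpha\delta\xi .\label{xi2}
\end{align}
Until the end of this section, $U\ne U_e$ is a decreasing profile. By \eqref{xi1}, $\xi(0)\ne0$. By \eqref{xi2}, $(d+4)\xi'=4\phi q'\xi$ at $z=0$. We also note that
\begin{equation}\label{obs}
 \text{if $\delta>0$ on $[Z,\infty)$ with $Z>0$, then $\xi\dot\xi<0$ on $[Z,\infty)$.}
\end{equation}
Indeed, otherwise the last form of \eqref{xi2} gives $\xi\dot\xi>0$ from some point on. Then $|\dot\xi|$ eventually increases, whereas $\xi\to1/c-1/2$.

\begin{lemma}\label{lem:xi}
We have $\xi>0$ on $[0,\infty]$. Hence $y<2$, $c<2$, and $\alpha>y$ for $z>0$.
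\end{lemma}

\begin{proof}
Suppose that $\inf\xi<0$. If $\xi(\infty)<0$, then $c>2$, so $\delta>0$ for large $z$, and by \eqref{obs} $\xi$ increases to its limit. The infimum is therefore attained. It is not attained at $0$, where $\xi'$ has the sign of $\xi$. At an interior minimum, \eqref{xi2} gives $\delta\le0$. Since $zq'-q=-q\delta/2$, equation \eqref{xi1} becomes
\[
 (2\alpha-d-2)|\xi|=\tfrac n2-\tfrac12q\delta\ge\tfrac n2 .
\]
But $|\xi|<\frac12$ because $q'>0$. Thus $\alpha>d$, a contradiction.

So $\xi\ge0$, and $\xi>0$ by uniqueness for \eqref{xi2}. Finally, (T) and the first form of \eqref{xi2} give $|\dot\xi|\lesssim z^{-2}\sup_{[z,\infty)}\xi$, which rules out $\xi(\infty)=0$.
\end{proof}

We may now define $h=\dot\xi/(\alpha\xi)$ and $e=-\eta/\xi$. Then $h(0)=4/(d+4)$ and $h(\infty)=0$. Equations \eqref{xi1} and \eqref{xi2} give
\begin{gather}
 j=\delta+h(\alpha-y),\qquad K=\alpha-\tfrac h2(\alpha-y),\qquad
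 e=d+2-z-(2-h)\alpha,\qquad \dot e=-2z-h\alpha e,\label{he}\\
 \dot h=2\delta+h(z+5\alpha-2y-d-4)-h^2(2\alpha-y).\label{h}
\end{gather}

\begin{lemma}[The main pointwise bound]\label{lem:h}
We have $h\le4/(d+4)$. In particular, $K\ge y$.
\end{lemma}

\begin{proof}
At the levels $h=1$ and $h=\frac12$, the right side of \eqref{h} equals, respectively,
\[
 A_1=z+\alpha-y-d,\qquad A_2=\tfrac12\bigl(z-\tfrac32y+4-d\bigr).
\]
By \eqref{sys}, $\dot A_1=2(d-1)y$ where $A_1=0$, and $\dot A_2=d-4+\frac34\alpha y$ where $A_2=0$. If $h$ reached $1$, then $A_1\ge0$ at that point and $A_1>0$ afterwards, so $h$ could not tend to $0$. Hence $h<1$. In the same way $h<\frac12$ when $d\ge5$.

Suppose that $h$ has a maximum at which $\Pi:=(d+4)h-4>0$. Put $Q=(1-2h)\alpha+hy$. Since $\dot h=0$, equation \eqref{h} and its derivative give
\begin{align*}
 hz&=\Pi+(2-h)Q,\\
 \ddot h&=2hz+(2-h)\bigl((2h-1)\dot\alpha-h\dot y\bigr)
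 =2\Pi+(2-h)(1-h)\alpha(Q+hy).
\end{align*}
The last step uses $\dot\alpha=\alpha j$ and \eqref{he}. If $h\le\frac12$, then $Q\ge0$. If $\frac12<h<1$, then $d\le4$, so $(1-h)\alpha<2$, while $(2-h)Q>-\Pi$. In both cases $\ddot h>0$, a contradiction.
\end{proof}

\subsection{The size of the oscillations}

Let $z_1<\dots<z_N\le z_*$ be the zeros of $\delta$. Since $\xi\dot\xi>0$ near the origin, \eqref{obs} shows that $N\ge1$. Put $g(s)=s-1-\log s$ and
\begin{equation}\label{energy}
 \E=2g(y)+n\,g(\beta/n),\qquad\text{so that}\qquad \dot\E=(z/\beta-1)\delta^2 .
\end{equation}
For $d=3$ this is the Lyapunov function used in \cite{LSZ} for the stationary core. Define $\epsilon_d=4/(n(d+4)+4)$, and define $b_d$ by the table
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccccccc}
 d&3&4&5&6&7&8&9&\ge10\\\hline
 \epsilon_d&4/11&1/5&4/31&1/11&4/59&1/19&4/95&\le1/29\\
 b_d&0.4&0.4&0.32&0.26&0.22&0.19&0.16&0.14
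\end{array}
\]

\begin{lemma}[Amplitude]\label{lem:amp}
On $(0,z_1]$ we have $h>0$ and $y<\alpha<2y$. On $[z_1,z_*]$ we have $\E\le2g(1+\epsilon_d)$ and $|w|\le\epsilon_d$. On $[z_1,\infty)$ we have $|\delta|\le b_d$ if $d\ge4$, and $-0.4\le\delta\le0.54$ if $d=3$.
\end{lemma}

\begin{proof}
By \eqref{h}, $h$ cannot reach $0$ while $\delta>0$. At $z_1$ we have $w>0$. Comparing \eqref{sys} with \eqref{he} there gives $nw=j=h(1-w)$. Thus $h(z_1)>0$, and Lemma~\ref{lem:h} gives $w(z_1)\le\epsilon_d$. On $(0,z_1]$ the function $q'=\alpha/(2y)$ increases to $1/y(z_1)<1$, so $\alpha<2y$.

By \eqref{energy}, $\E\le2g(1+\epsilon_d)$ on $[z_1,z_*]$. The function $g(1+s)/s^2$ decreases on $(-1,\infty)$. Hence $|w|\le\epsilon_d$ there and, for $n\ge2$, $|\delta|\le\sqrt{2n}\,\epsilon_d\le b_d$. For $n=1$ we use
\[
 2g(15/11)<0.107<\min\{g(0.6),\,g(1.54)\}.
\]
Beyond $z_*$, $\delta$ keeps its sign and $|\delta|$ decreases.
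\end{proof}

\subsection{Dimensions $d\ge10$}

\begin{proposition}\label{prop:ten}
If $d\ge10$, there is no decreasing profile other than $U_e$.
\end{proposition}

\begin{proof}
Suppose that there is one. As long as $h>0$, set $\mu=2\delta/h$ and $\theta=\mu+z+8-d-2w$. From \eqref{sys}, \eqref{he} and \eqref{h},
\begin{align}
 \dot h/h&=\theta-4-5\delta-h(2\alpha-y),\label{t1}\\
 \dot\theta&=2(d-10)+(2-\mu)\theta+8w+10\delta+6\mu\delta-6\delta(\delta+w),\label{t2}\\
 2nw&=\delta(\theta-\mu-4-2\delta)+\alpha h(\alpha-y).\label{t3}
\end{align}
We claim that $\theta>h>0$ for all $z$. This holds near $0$, where $\theta(0)=14$. By \eqref{t1}, $h$ cannot vanish while $\theta\ge0$. At a first point where $\theta=h$, substituting $\delta=\mu h/2$ gives
\[
 \frac{\dot\theta-\dot h}{h}\ge6-h+\bigl(4+\tfrac52h\bigr)\mu+\bigl(3-\tfrac32h\bigr)\mu^2+(8-6\delta)\frac wh .
\]
Here $h\le\frac27$ and $n\ge8$. If $w\ge0$, then $\delta\le1$ because $\alpha\ge y$, so the last term is nonnegative. If $w<0$, we use $8-6\delta<9$ and \eqref{t3} to bound it below by $-\frac9{32}(\frac97\mu^2+4|\mu|)$. In both cases the right side is at least $5.7-5.9|\mu|+2.2\mu^2>0$. This proves the claim.

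By (T) and \eqref{h}, $h\sim-2\delta/z$ at infinity. Since $h>0$, this gives $c<1$ and $\mu\sim-z$. Equation \eqref{t2} then reads $\dot\theta=(z+o(z))\theta+G$, with
\[
 G\to2(d-10)+(12n-8)(1-c)>0 .
\]
By (T), $\theta<0$ for large $z$, which contradicts the claim.
\end{proof}

\section{Spectral analysis and linearized flow}\label{sec:spec}

In this section $U$ is any decreasing profile. If $U\ne U_e$, then $d\le9$ by Proposition~\ref{prop:ten}.

\subsection{Closed realization and spherical harmonic reduction}\label{sec:real}

Write $L=L_0-\mathcal K$ with $L_0=-\Delta+\frac12\Lambda$. The free semigroup is
\[
 e^{-sL_0}f=e^{-s}\bigl(e^{(1-e^{-s})\Delta}f\bigr)(e^{-s/2}\,\cdot).
\]
Its norm on $L^p$ is at most $e^{-\vartheta s}$, with $\vartheta=1-\frac d{2p}>0$. For $s\le1$ it gains one derivative at the cost $s^{-1/2}$. By Lemma~\ref{lem:tail}(iii) and the Sobolev and Rellich theorems, $\mathcal K$ is bounded from $W^{1,p}$ to $L^p$ and compact from $W^{2,p}$ to $L^p$. Duhamel's formula therefore defines $e^{-sL}$ and shows that $e^{-sL}-e^{-sL_0}$ is compact.

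So the essential growth bound of $e^{-sL}$ is at most $-\vartheta$. By \cite[Section~V.3]{EN}, the spectrum of $L$ in $\{\Re\lambda\le\vartheta/2\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, the semigroup decays exponentially on the spectral complement of those with $\Re\lambda\le0$. By smoothing, generalized eigenfunctions belong to every $W^{k,p}$.

Let $f=r^lu(z)Y(x/r)$ be such a function, where $Y$ is a spherical harmonic of degree $l$. Put
\[
 \nu=d+2l,\qquad F=\T_\nu^{-1}u,\qquad I=\int_z^\infty F .
\]
(The integral $I$ is used only for $l\ge1$.) The radial Sobolev inequality and H\"older's inequality give
\begin{equation}\label{apriori}
 |u|\lesssim r^{-l-(d-1)/p},\qquad |F|\lesssim r^{-l-d/p}\qquad(r\ge1).
\end{equation}
We have $\Delta^{-1}f=-r^lIY$ for $l\ge1$, and $-Lf=r^l(\mathcal N_lu)Y$ with
\[
 \mathcal N_lu=2zu''+(\nu+2y-z)u'+\bigl(l\phi+2U-1-\tfrac l2\bigr)u+U'(2zF-lI).
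\]
The Leibniz rule gives the partial localization $\mathcal N_l\T_\nu=\T_\nu\M_l$ (compare \cite{LZ}), where
\begin{multline*}
 \M_lF=2zF''+(\nu+2+2y-z)F'+\bigl((l+2d)\phi-2z\psi-1-\tfrac l2\bigr)F\\
 +l\psi I-2l(l-1)\T_\nu^{-1}(\psi I).
\end{multline*}
Thus $Lf=\lambda f$ implies $\M_lF=-\lambda F$. Differentiating \eqref{phi} gives
\begin{equation}\label{psi}
 2z\psi''+(d+4+2y-z)\psi'+\bigl((2d+2)\phi-2z\psi-2\bigr)\psi=0 .
\end{equation}
With $\kappa=(K-y)/z\ge0$, it follows that for $l\ge1$
\begin{equation}\label{Mpsi}
 \M_l\psi=\bigl(1-\tfrac l2-2(l-1)\kappa\bigr)\psi-2l(l-1)\T_\nu^{-1}(\phi\psi).
\end{equation}

\begin{lemma}[Maximum principle]\label{lem:mp}
Let $\mathcal P=2z\partial_z^2+a\partial_z+b+\mathcal I$ have smooth real coefficients on $[0,\infty)$, with $a(0)>0$, where $\mathcal I$ is an integral operator with real kernel. Let $\mathcal P^+$ be obtained by replacing this kernel by its absolute value. Suppose that $\mathcal Pf=-\lambda f$ with $f\not\equiv0$ smooth. Suppose also that there are smooth $f_*,\chi>0$ such that $\mathcal P^+f_*<0$ on $[0,\infty)$, $\mathcal P^+\chi\le0$ for large $z$, and $f=o(\chi)$ at infinity. Then $\Re\lambda>0$.
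\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the function $\bar f=f_*+\varepsilon\chi$ satisfies $\mathcal P^+\bar f<0$. The ratio $|f|/\bar f$ attains its maximum at some $Z\ge0$. After multiplying $f$ by a complex constant, we have $|f|\le\bar f$ and $f(Z)=\bar f(Z)$. Then $-\Re\lambda\,\bar f=\Re\mathcal Pf\le\mathcal P^+\bar f<0$ at $Z$.
\end{proof}

\subsection{The radial spectrum}

The operator $-\M_0$ is self-adjoint with compact resolvent for the weight $z^{d/2}\exp(-\frac z2+\int_0^z\phi)$. At infinity, the solutions of $\M_0F=-\lambda F$ behave either like $z^{\lambda-1}$ or like $e^{z/2}$ times a power, and these expansions can be differentiated; see \cite[Section~3]{CZ}. We use Sturm's oscillation theorem \cite{Ze}: the regular solution at $\lambda$ has as many zeros as there are eigenvalues below $\lambda$. Since $\M_0\Lambda\phi=\Lambda\phi$, exactly $N$ eigenvalues lie below the eigenvalue $-1$.

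\begin{proposition}[Radial gap]\label{prop:rad}
The operator $-\M_0$ has no eigenvalue in $(-1,0]$.
\end{proposition}

\begin{proof}
The substitution $F=\phi^2v$ turns $\M_0$ into
\[
 \mathcal Av=2zv''+(d+2+2y-4\alpha-z)v'+\Bigl(1+\frac{\alpha(\alpha-y)}z\Bigr)v .
\]
If $U=U_e$, then $\alpha=y$ and the eigenfunction at $-1$ is constant. For any other eigenfunction, $G=v'$ solves
\[
 2zG''+(d+4-2y-z)G'-2y'G=-\lambda G .
\]
Since $y'>0$, Lemma~\ref{lem:mp} with $f_*=1$ and $\chi=e^{z/4}$ gives $\lambda>0$.

Now let $U\ne U_e$, and let $z_0<z_1$ be the first zero of $w$. The functions $S=q\delta$ and $S_0=q-z=-qw$ satisfy
\[
 \mathcal AS=S,\qquad \mathcal AS_0=-\delta(w+\delta).
\]
The second identity follows from $\mathcal Aq=\beta$, which is a form of \eqref{phi}. Let $\rho>0$ solve $\dot\rho=(d+2y-4\alpha-z)\rho$, and put $[v_1,v_2]=\rho(v_1\dot v_2-\dot v_1v_2)$. Then $[v_1,v_2]\dot{}=2z\rho(v_1\mathcal Av_2-v_2\mathcal Av_1)$. Moreover, $[S_0,S]=\rho q^2D$, where
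\[
 D=w\dot\alpha+y\delta^2=D_0-zw\delta,\qquad D_0=(1+2w)\delta^2+nw\delta+2\beta w^2 .
\]

\emph{Step 1. Positivity of $D$.} On $(0,z_0]$ we have $w\le0$ and $\delta+2w=2y-\alpha>0$. Hence $[S_0,S]\dot{}=2z\rho q\delta\bigl(\delta(w+\delta)-qw\bigr)>0$, and $D>0$ there. Where $w\delta\ge0$, $D>0$ by Lemma~\ref{lem:tail}(ii). The remaining points lie in $[z_1,z_*]$ and have $D\ge D_0$. There $n^2<8\beta(1+2w)$, because $n<8(1-2\epsilon_d)$ and $n^2<8(n-b_d)$ for $d\le9$. So $D_0>0$.

\emph{Step 2. Choice of a constant.} If $N=1$, put $\ell=0$. If $N\ge2$, define $\ell>0$ by $n\,g(1+\ell/n)=\E(z_2)$. Since $\E$ decreases on $(0,z_*]$, we have $\delta(z_0)\ge\ell$. For the same reason, $|\delta|\le\ell$ on $[z_2,\infty)$ and $w\ge-\ell$ on $[z_2,z_*]$. As in Lemma~\ref{lem:amp}, $\ell\le0.54$ if $d=3$ and $\ell\le b_d$ if $d\ge4$. We claim that
\begin{equation}\label{ell}
 n^2\le8(1-\ell)(n-b_d).
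\end{equation}
For $d\le8$ this is read off from the table. For $d=9$ it suffices to prove $\ell\le0.1$.

So let $d=9$, $N\ge2$ and $E=\E(z_2)^{1/2}$. The function $2g(s)/(s-1)^2$ lies between $1$ and $1/s$. Hence, on $[z_1,z_*]$,
\[
 \frac{\delta^2}{14.32}\le\E\le\frac{w^2}{0.95}+\frac{\delta^2}{13.68}.
\]
In particular, $w(z_1)$ and $-w(z_2)$ are at least $\sqrt{0.95}\,E$. After $z_2$, the function $w$ returns to $0$ before $z_*\le7.16$, with speed $\dot w\le3.79E$. Thus $\log r$ increases by more than $\frac14$, and $z_2<7.16\,e^{-1/2}<4.35$. On $[z_1,z_2]$ we therefore have $1-z/\beta>\frac13$. We also have $y<1.05$ and $\E\ge E^2$ there, so
\[
 \E(z_1)-E^2\ge\frac13\int_{w(z_2)}^{w(z_1)}\frac{|\delta|}{y}\,dw
 \ge\frac{\pi\sqrt{13.68\cdot0.95}}{2\cdot3.15}\,E^2>\frac53E^2 .
\]
Since $\E(z_1)\le\epsilon_9^2$, we get $\ell^2\le14.32E^2\le14.32\cdot\frac38\epsilon_9^2<0.01$. This proves \eqref{ell}.

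\emph{Step 3. A Riccati equation.} Let $v$ be the regular solution of $\mathcal Av=0$ with $v(0)=1$. Put $\W=[v,S]$, $\W_0=[v,S_0]$ and $\Xi=y(w+\delta)$. Then
\begin{equation}\label{W}
 \dot\W=2z\rho vS,\qquad \dot\W_0=-\frac\Xi z\,\dot\W,\qquad \rho q^2Dv=S_0\W-S\W_0 .
\end{equation}
Thus $\W>0$ near the origin. As long as $\W>0$, the function $R=-z\W_0/\W$ satisfies
\begin{equation}\label{ric}
 \dot R=2\Xi+\frac2D(R-\Xi)(D_0-R\delta^2).
\end{equation}
Define a continuous, locally Lipschitz function $\underline R$ by
\[
 \underline R=\begin{cases}
 \Xi,&z\le z_0,\\
 2w+\max\{\delta,\ell\},&z\ge z_0,\ w\ge0,\\
 \ell,&z>z_0,\ w\le0 .
 \end{cases}
\]
We show that it is a subsolution of \eqref{ric}, that is,
\[
 \mathcal B:=\bigl(\Xi-\tfrac12\dot{\underline R}\bigr)D+(\underline R-\Xi)(D_0-\underline R\delta^2)\ge0\qquad\text{a.e.}
\]

(a) Let $z\le z_0$. By Lemma~\ref{lem:amp}, $\dot\alpha>\alpha(2-\alpha)$ and $0<2y-\alpha<\alpha$. Hence
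\[
 2\Xi-\dot\Xi=y\bigl(\dot\alpha-(2y-\alpha)(1-\alpha)\bigr)>0 .
\]
So $\mathcal B>0$, and $\Xi/z$ is decreasing. By \eqref{W}, for small $z$ the ratio $R/z$ is a weighted mean of $\Xi(s)/s$ over $(0,z)$. Therefore $R>\underline R$ near the origin.

(b) Let $w\ge0$ and $m=\max\{\delta,\ell\}$. Then $m\le1$, $\dot m\le0$ by Lemma~\ref{lem:tail}(ii), and
\[
 \mathcal B=\bigl(yw-\tfrac12\dot m\bigr)D+\bigl(w(\alpha-y)+m-\delta\bigr)\bigl((1-m)\delta^2+nw\delta+2\beta w^2\bigr).
\]
The last factor is nonnegative. This is clear if $\delta\ge0$, and it follows from \eqref{ell} if $\delta<0$.

(c) Let $z>z_0$ and $w=-a<0$. Then
\[
 \mathcal B=\ell P+zya\delta(\delta-a),\qquad P=D_0+(\Xi-\ell)\delta^2 .
\]
If $\delta=-b\le0$, the second term of $\mathcal B$ is nonnegative, and
\[
 P\ge(1-b-\ell)b^2+(\beta-2b)ab+2\beta a^2 .
\]
For $d\ge4$ all three coefficients are positive. For $d=3$ they are at least $0.06$, $-0.2$ and $1.2$. So $P\ge0$ in both cases.

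If $\delta>0$, then $z_2<z\le z_*$. Hence $a,\delta\le\ell$ and $a\le\frac4{11}$, and
\[
 P=(1-\ell)\delta^2-na\delta+2na^2+\delta(\delta-a)(y\delta-2a).
\]
For $\delta\ge a$ we have $(\delta-a)(2a-y\delta)\le a^2(2-y)^2/(4y)\le a^2$. Thus
\[
 P\ge(1-\ell)\delta^2-na\delta+(2n-\ell)a^2\ge0
\]
by \eqref{ell} and $\ell\le2b_d$, and so $\mathcal B\ge0$. For $\delta<a$ we have $P\ge na^2$ and $z\le\beta\le4n$, so $\mathcal B\ge\ell na^2-na^3\ge0$.

\emph{Step 4. Conclusion.} By comparison, $R\ge\underline R$ as long as $\W>0$. The quadratic term in \eqref{ric} is nonpositive, so $R$ is also locally bounded above. Since $D>0$, the functions $\W$ and $\W_0$ cannot vanish together. Hence $\W>0$ on $(0,\infty)$. It follows that $S$ vanishes between any two zeros of $v$, so $v$ has at most $N+1$ zeros. Thus there is no eigenvalue in $(-1,0)$.

Suppose that $v$ is an eigenfunction. Then $\W$ and $\W_0$ tend to $0$. By \eqref{W}, for large $z$ the ratio $R/z$ is a weighted mean of $\Xi(s)/s$ over $(z,\infty)$. If $c<1$, then $\Xi<0$ there, so $R<0\le\underline R$. If $c>1$, then $N\ge2$, and
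\[
 \limsup_{z\to\infty}R\le c(c-1)<2(c-1)+\ell=\lim_{z\to\infty}\underline R .
\]
Both cases contradict $R\ge\underline R$.
\end{proof}

\subsection{The translation sector}

\begin{proposition}[The degree-one spectrum]\label{prop:one}
In degree one, the only eigenvalue with $\Re\lambda\le0$ is $-\frac12$. It has no Jordan chain, and its eigenfunctions have $F\in\operatorname{span}\{\psi\}$.
\end{proposition}

\begin{proof}
By \eqref{Mpsi}, $\M_1\psi=\frac12\psi$. Put $F=\psi H$ and $a=d+4+2y-z-4K$. Then
\[
 \psi^{-1}\M_1F=2zH''+aH'+(\tfrac12-\phi)H+I .
\]
Since $I'=\phi'H$, one differentiation removes the nonlocal term. With $G=H'$,
\[
 (\psi^{-1}\M_1F)'=\mathcal GG:=(2zG'+aG)'+(\tfrac12-\phi)G .
\]
This is the wave operator reduction. For generalized eigenfunctions, $G$ grows at most polynomially. It suffices to prove that $\mathcal GG=-\lambda G$ and $\Re\lambda\le0$ imply $G=0$. Indeed, a Jordan vector at $-\frac12$ would also give a solution of this equation, and would thus be a multiple of $\psi$.

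For $U_e$ we have $\mathcal G1=-2y'-\frac12-\phi<0$, and Lemma~\ref{lem:mp} applies with $\chi=e^{z/4}$.

For $U\ne U_e$, let $G_*>0$ solve $\dot G_*=(\frac12e-a)G_*$. It tends to infinity at $0$ and grows exponentially at infinity, so $|G|/G_*$ attains its maximum in $(0,\infty)$. By the proof of Lemma~\ref{lem:mp}, we need only show that $\mathcal GG_*<0$. Using \eqref{he},
\[
 \frac{2z\,\mathcal GG_*}{G_*}=Xe-\frac{e^2}4-2y,\qquad
 X:=(1-h)(\alpha-y)-1=-w-j .
\]
This is negative if $Xe\le0$. It is also negative if $|X|\le1$ and $y>\frac12$. We check that one of these conditions always holds. Note that $X\ge-1$.

For $z\le z_1$ we have $e=\beta-z+\delta+h\alpha>0$ and $X<w\le\epsilon_d$. So either $Xe\le0$, or $0<X<1$ and $y>1$.

Let $z>z_1$. If $X\le0$, then $y>\frac12$. For $z\le z_*$ this follows from Lemma~\ref{lem:amp}. For $z>z_*$ it holds because $w<0$ would force $j<0$ and $X>0$.

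It remains to treat $X>0$ and $e>0$. The inequality $e>0$ means $z(2-y)<ny$, and \eqref{sys} gives
\[
 X=-w+\alpha^{-1}\bigl((z-\beta)\delta-2\beta w\bigr).
\]
\begin{itemize}
\item If $\delta\le0$ and $z\le z_*$, then $y>\frac12$ and $X\le(n+1)\epsilon_d+\frac n2b_d\le1$ by the table.
\item If $\delta<0$ and $z>z_*$, then $w<0$ and $\beta<z<ny$. Hence $n|w|<|\delta|\le0.4$. So $y>0.6$ and $X\le(n+1)|w|\le0.8$.
\item If $\delta>0$, then $w<0$ by Lemma~\ref{lem:tail}(ii), so $z\le z_*$ and $y>\frac12$. From $z-\beta<nw-\delta$ we get $(z-\beta)\delta-2\beta w\le n\alpha|w|+w^2$. Since $\alpha\ge1$, we obtain $X\le\epsilon_d(n+1+\epsilon_d)<1$.\qedhere
\end{itemize}
\end{proof}

\subsection{Higher angular modes}

The dimensions $3$ and $4$ require a lower bound on
\[
 V:=n+q(K-2).
\]
By \eqref{psi}, this function satisfies
\begin{equation}\label{V}
 \T_{d+4}(\kappa\psi)=V\phi\psi .
\end{equation}
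For $U_e$ we have $V=0$. Otherwise \eqref{he} gives
\begin{equation}\label{V2}
 V=\xi\bigl(2\sigma+h(2y-z)\bigr),\qquad e=\sigma-z+hy=\beta-z+j+hy .
\end{equation}

\begin{lemma}\label{lem:V}
Let $d\in\{3,4\}$. At each point one of the following holds:
\begin{enumerate}
\item[(a)] $K\ge2$ and $V\ge n$;
\item[(b)] $z>z_1$, $\alpha<K<2$ and $V>n+2(K-2)$;
\item[(c)] $K<2$, and $V\ge2\xi\sigma$ if $d=3$, $V\ge\frac32\xi\sigma$ if $d=4$.
\end{enumerate}
Moreover, $V+2>\frac35\sigma\alpha$ if $d=3$.
\end{lemma}

\begin{proof}
For $U_e$, (c) holds. Let $U\ne U_e$ and $K<2$. If $h<0$, then $z>z_1$ and $K>\alpha$. In that case (b) holds if $q<2$. If $q\ge2$, then $z\ge2y$ and (c) holds by \eqref{V2}.

If $h\ge0$, then $j\ge\delta$ and $j=2+\alpha-2K>-\delta$, so $j>0$. This forces $z\le z_*$, since otherwise $\delta>0$ on $[z,\infty)$ and \eqref{obs} gives $h<0$. Hence $e>0$ by \eqref{V2}. For $d=3$ this gives $q<(1+z)/2<2$, so $h(2y-z)\ge0$. For $d=4$ it gives $z<\sigma+hy$, so $V\ge(2-h)\xi\sigma\ge\frac32\xi\sigma$. Thus (c) holds.

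Now let $d=3$. In case (a), $\sigma\le1$ and $\alpha<3$, so the last inequality is clear. In case (b), $K>\alpha\ge1.46$, and
\[
 V+2>2K-1>\tfrac35(5-2K)K>\tfrac35\sigma\alpha .
\]
In case (c) we may assume $2\xi<\frac35\alpha$, so $\xi<1$. Since $\sigma\le5-2y=5-2\alpha/(1+2\xi)$, maximizing in $\alpha$ gives
\[
 \sigma\bigl(\tfrac35\alpha-2\xi\bigr)\le\frac5{24}\,\frac{(3+2\xi)^2}{1+2\xi}\le\frac{15}8<2 .\qedhere
\]
\end{proof}

\begin{proposition}[Exclusion in degrees $l\ge2$]\label{prop:high}
For $l\ge2$ there is no eigenvalue with $\Re\lambda\le0$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:mp} with $\chi=(1+z)^{-1-\gamma}$, where $0<\gamma<\frac{d-1}{2p}<1$. By \eqref{apriori}, $u$ and $F$ are $o(\chi)$. For both operators used below, $\mathcal P^+\chi=(\gamma-\frac l2+o(1))\chi$, which is negative for large $z$. It remains to find $f_*$. Put $m=l-1$.

\emph{Step 1. Dimension $d=3$.} We take $\mathcal P=\mathcal N_l$. Its nonlocal part is
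\[
 U'(2zF-lI)=\frac{\sigma\psi}{\nu-2}\Bigl(l\int_z^\infty u-(l+n)\,2z\,\T_\nu^{-1}u\Bigr).
\]
Let $f_*=\T_\nu\psi=(\sigma+2m)\psi>0$. Passing to $\mathcal N_l^+$ reverses the sign of the last term. By \eqref{Mpsi}, \eqref{V} and $\kappa\ge0$,
\[
 \mathcal N_l^+f_*=\T_\nu\M_l\psi+2\,\frac{l+1}{2l+1}\,\sigma\alpha\phi\psi
 \le-2\phi\psi\Bigl(m(V+l)-\frac{l+1}{2l+1}\,\sigma\alpha\Bigr).
\]
This is negative by Lemma~\ref{lem:V}.

\emph{Step 2. Dimensions $d\ge4$.} We take $\mathcal P=\M_l$ and $f_*=\psi$. With $B=\T_\nu^{-1}\psi>0$, an integration by parts puts the nonlocal part in the form
\[
 l(\psi-2mB)\int_z^\infty F-2lm\,\T_\nu^{-1}(2zBF).
\]
Here $\psi-2mB=\T_\nu^{-1}(-U')>0$. Setting $\tau=1+2zB/\phi$, we obtain from \eqref{Mpsi}
\begin{equation}\label{Mplus}
 \M_l^+\psi=\bigl(1-\tfrac l2-2m\kappa\bigr)\psi+2lm\,\T_\nu^{-1}\bigl((2\tau-3)\phi\psi\bigr).
\end{equation}
Moreover, $\tau(0)=1$ and
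\begin{equation}\label{tau}
 \dot\tau=\nu-2-(\nu-2-\alpha)\tau .
\end{equation}
If $3\alpha\le\nu-2$ everywhere, then $\tau<\frac32$ and $\M_l^+\psi<0$. This covers $U_e$, for which $\alpha<2$ and $\nu\ge8$. For the other profiles $\alpha\le2+b_d$, which covers every case except $(d,l)=(4,2)$.

\emph{Step 3. The case $d=4$, $l=2$, $U\ne U_e$.} By \eqref{V} and \eqref{Mplus},
\[
 \M_2^+\psi=-2\,\T_8^{-1}\bigl((V-4\tau+6)\phi\psi\bigr).
\]
So it suffices to show $V>4\tau-6$. From $\alpha\le2.4$ and \eqref{tau} we get $4\tau-6<\frac23$. This settles cases (a) and (b) of Lemma~\ref{lem:V}, where $V>1$; in case (b) we use $\alpha\ge1.6$.

In case (c), $V>3\xi>0$, so we may assume $\tau>\frac32$. Equation \eqref{tau} gives $\T_4(y\tau)=6y$, hence $y\tau\le\frac32\max_{[0,z]}y$. This maximum therefore exceeds $y(z)$, so it is attained at a zero of $\delta$. By Lemma~\ref{lem:amp}, $y<1.2$, $y\tau\le1.8$ and $\alpha\ge1.6$. Combining our two bounds on $\tau$, we find
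\[
 y(4\tau-6)\le\tfrac34\cdot\tfrac23y+\tfrac14(7.2-6y)=1.8-y<\tfrac32(1.6-y)\le3y\xi .\qedhere
\]
\end{proof}

\subsection{The full unstable spectrum}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
The projections onto spherical harmonics are bounded on $L^p$ and commute with $L$. So generalized eigenfunctions with $\Re\lambda\le0$ can be studied one degree at a time. Proposition~\ref{prop:high} excludes $l\ge2$. Proposition~\ref{prop:one} leaves only the functions $\partial_iU$ in degree one.

In degree zero, $F=\T_d^{-1}u$ is bounded and smooth. A Jordan chain of $L$ therefore gives a Jordan chain of the self-adjoint operator $-\M_0$. So the chain has length one. By Proposition~\ref{prop:rad}, its eigenvalue is $-1$ or one of the $N$ simple eigenvalues below $-1$. Conversely, for these eigenvalues $F\sim Cz^{\lambda-1}$, so $\T_dF$ is an eigenfunction of $L$ in $L^p$. The gap $\varepsilon_0$ exists because only finitely many eigenvalues have $\Re\lambda\le\vartheta/2$.
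\end{proof}

\section{Nonlinear stability}\label{sec:nl}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Put $\mathcal Q(f_1,f_2)=\nabla\cdot(f_1\nabla\Delta^{-1}f_2)$ for $f_1,f_2\in L^p$. The Hardy--Littlewood--Sobolev inequality and heat kernel bounds give
\begin{equation}\label{bil}
 \|e^{s\Delta}\mathcal Q(f_1,f_2)\|_{L^p}\lesssim s^{-d/(2p)}\|f_1\|_{L^p}\|f_2\|_{L^p},
\end{equation}
with $d/(2p)<1$. The usual contraction argument makes \eqref{KS} locally well posed in $L^p$. For positive times, the solution is smooth with values in every $W^{k,p}$ and depends smoothly on the datum.

\emph{Step 1. The stable manifold in similarity variables.} With $s=-\log(T-t)$, the remainder solves $\partial_sv+Lv=\mathcal Q(v,v)$. Let $\Pi_{\rm u}$ be the Riesz projection onto the $N+1+d$ unstable modes, and let $\Pi_{\rm s}=I-\Pi_{\rm u}$. Since $\mathcal Kf=\mathcal Q(U,f)+\mathcal Q(f,U)$ and $U\in L^p$, Duhamel's formula extends \eqref{bil} to $e^{-sL}$ for $s\le1$. By Theorem~\ref{thm:spec} and Section~\ref{sec:real}, for $s>0$ the bilinear maps
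\[
 e^{-sL}\Pi_{\rm s}\mathcal Q\qquad\text{and}\qquad e^{sL}\Pi_{\rm u}\mathcal Q
\]
have norms $O\bigl((1+s^{-d/(2p)})e^{-3\varepsilon_0s/2}\bigr)$ and $O(e^{-s/2})$, respectively. For small $v_{\rm s}\in\operatorname{Ran}\Pi_{\rm s}$, consider
\[
 v(s)=e^{-sL}v_{\rm s}+\int_0^se^{-(s-s')L}\Pi_{\rm s}\mathcal Q(v,v)\,ds'
 -\int_s^\infty e^{-(s-s')L}\Pi_{\rm u}\mathcal Q(v,v)\,ds' .
\]
The integral terms define a bounded bilinear map, both for the norm $\sup_se^{\varepsilon_0s}\|v(s)\|_{L^p}$ and for the unweighted supremum norm. So there is a unique small solution. It depends smoothly on $v_{\rm s}$ and satisfies $\|v(s)\|_{L^p}\lesssim e^{-\varepsilon_0s}\|v_{\rm s}\|_{L^p}$.

Put $\Gamma(v_{\rm s})=\Pi_{\rm u}v(0)=O(\|v_{\rm s}\|_{L^p}^2)$. Every solution that stays small for all $s\ge0$ satisfies the integral equation. Hence the small global solutions are exactly those starting on the graph of $\Gamma$. Parabolic smoothing upgrades their decay to every $W^{k,p}$ for $s\ge\log2$.

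\emph{Step 2. The blow-up time and point.} For $u_0$ near $U$, the solution exists on $[0,\frac34]$. For $(T,x_*)$ near $(1,0)$, its remainder at the time $t=T-\frac12$ is
\[
 \Theta(u_0,T,x_*)=\tfrac12\,u\bigl(T-\tfrac12,\;x_*+\cdot/\sqrt2\bigr)-U .
\]
The dilation factor here is fixed, and $u$ is evaluated at a positive time. So $\Theta$ is $C^1$ with values in $L^p$. At $(U,1,0)$ we have $\Theta=0$ and
\[
 \partial_T\Theta=\Lambda U,\qquad \nabla_{x_*}\Theta=\sqrt2\,\nabla U,\qquad
 \partial_{u_0}\Theta=e^{-(\log2)L}.
\]
Write $u_0=U+v_0+\sum_i\mathbf c_if_i$ with $v_0\in X_0$, and consider the equation
\[
 \Pi_{\rm u}\Theta-\Gamma(\Pi_{\rm s}\Theta)=0 .
\]
At the base point, the derivatives of the left side in $\mathbf c_i$, $T$ and $x_*$ are $2^{-\lambda_i}f_i$, $\Lambda U$ and $\sqrt2\,\nabla U$. They form a basis of $\operatorname{Ran}\Pi_{\rm u}$. The implicit function theorem gives the $C^1$ maps $\mathbf c$, $T$, $x_*$, together with their local uniqueness. Both assertions of the theorem now follow from Step~1. Finally, $\|\widetilde u(t)\|_{L^\infty}\to0$, so the blow-up is of type~I and $(T-t)u(t,x_*)\to U(0)>0$.
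\end{proof}

\appendix
\section{Counting the profiles}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:class}]
By Proposition~\ref{prop:ten}, we may assume $d\le9$. We use shooting, as in \cite{HMV,BCKSV}. The new ingredient is the direction of crossing, which comes from Proposition~\ref{prop:rad}.

For $\gamma>1/d$, let $\phi_\gamma$ be the regular solution of \eqref{phi} with $\phi_\gamma(0)=\gamma$. Follow it as long as $0<\alpha<d$, and let $\mathcal Z(\gamma)$ be the number of zeros of $\delta$ on this interval. By Lemma~\ref{lem:tail}, the decreasing profiles are exactly the solutions that never leave this strip. Every exit is transversal. Indeed, $\dot\alpha=nz$ at $\alpha=d$, while $\dot\alpha=2z(d\phi-1)$ at $\alpha=0$, and the latter vanishes only for the constant solution. So the parameters with an exit form an open set, on which $\mathcal Z$ is locally constant.

Let $\gamma_0$ give a profile of index $N$, and put $F=\partial_\gamma\phi_\gamma|_{\gamma=\gamma_0}$. Then $\M_0F=0$. By Proposition~\ref{prop:rad} and the oscillation theorem, $F$ has exactly $N+1$ zeros and grows exponentially. Let $(\chi_1,\chi_2)$ be the difference between the values of $(\log y,\delta)$ for $\gamma$ and for $\gamma_0$. To first order in $\gamma-\gamma_0$ it equals $(\gamma-\gamma_0)\bigl(F/\phi,(F/\phi)\dot{}\,\bigr)$.

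Fix a large $Z$. For $\gamma\neq\gamma_0$ close to $\gamma_0$, the function $\delta$ has $N$ zeros on $(0,Z]$. Moreover, $|\chi_1|<|\chi_2|$ at $Z$, and $\chi_2(Z)$ has the sign of $(-1)^{N+1}(\gamma-\gamma_0)$. As long as $|\chi_1|,|\chi_2|\le\frac12$, system \eqref{sys} gives
\[
 \dot\chi_1=\chi_2,\qquad \dot\chi_2=(z+O(1))\chi_2+O(1)\chi_1\qquad(z\ge Z).
\]
So the inequality $|\chi_1|<|\chi_2|$ persists, and $|\chi_2|$ grows until it reaches $\frac12$. At that point $\delta$ has the sign of $\chi_2$ and $\delta\dot\delta>0$.

Property \eqref{escape} holds for every solution inside the strip. Hence $\delta$ vanishes at most once beyond $Z$, and by Lemma~\ref{lem:tail}(i) the solution leaves the strip. Since $\delta(Z)$ has the sign $(-1)^N$, we conclude that, near $\gamma_0$,
\[
 \mathcal Z(\gamma)=N\quad\text{for }\gamma\le\gamma_0,\qquad
 \mathcal Z(\gamma)=N+1\quad\text{for }\gamma>\gamma_0 .
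\]
Thus $\mathcal Z$ is a nondecreasing step function. It jumps from $N$ to $N+1$ exactly at the profiles of index $N$. It takes the value $0$ at $U_e$.

It remains to see that $\mathcal Z$ is unbounded. As $\gamma\to\infty$, the solution converges, locally uniformly in the variable $\gamma z$, to the regular solution of \eqref{sys} with the term $z\delta$ removed. This limiting orbit stays in the strip. It satisfies $\dot\E=-\delta^2$, so it tends to $(w,\delta)=(0,0)$ by LaSalle's principle. The characteristic equation there is $\lambda^2+n\lambda+2n=0$, whose roots are nonreal for $n\le7$. So $\delta$ has infinitely many simple zeros along the limiting orbit, and $\mathcal Z(\gamma)\to\infty$.
\end{proof}

\end{document}
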